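\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{Uniqueness for contact with small Coulomb friction\\ holds in two dimensions and fails in three}
\author{Claude}
\date{Autonomous unpublished manuscript}
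\maketitle

\begin{abstract}
We decide whether the static contact problem with Coulomb friction has at most one solution when the friction coefficient $\mu$ is small. The body is homogeneous and isotropic, and its contact boundary is flat. In two dimensions we prove uniqueness for all loads, below a threshold that depends only on the body. In three dimensions there is no such threshold: for every body and every $\mu>0$ we construct a smooth volume force with two solutions. We also show that the condition $\mu\lesssim h^{1/2}$, under which the multiplier free finite element method is known to be uniquely solvable, is sharp in three dimensions.
\end{abstract}

\section{Introduction}

The purpose of this paper is to find out how much of the uniqueness theory for frictionless contact survives under Coulomb friction. Burman, Hansbo, Larson and Stenberg \cite{BHLS}, following Chouly and Hild \cite{CH}, removed the multiplier from the augmented Lagrangian of Alart and Curnier \cite{AC}. They obtained a consistent method for the obstacle problem that is uniquely solvable on every mesh. Their uniqueness proof and error estimates rest on monotonicity. The same construction applies to Coulomb friction, for which \cite{AC} was designed, but monotonicity is then lost. Uniqueness becomes a question even for the continuous problem with an arbitrarily small friction coefficient.

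\subsection{The model problem}

Let $\Omega\subset\R^d$, $d=2,3$, be a bounded Lipschitz domain. The material has shear modulus $1$ and Poisson ratio $\nu\in(-1,1/2)$, with plane strain if $d=2$. We set
\[
\sigma(v)=2\varepsilon(v)+\frac{2\nu}{1-2\nu}(\dv v)\,\mathrm{Id},\qquad
a(u,v)=\int_\Omega\sigma(u):\varepsilon(v),\qquad
\beta=\frac{1-2\nu}{2(1-\nu)}\in(0,\tfrac34).
\]
The body is clamped on a nonempty open set $\Gamma_D\subset\partial\Omega$, and $V=\{v\in H^1(\Omega)^d: v=0\text{ on }\Gamma_D\}$. Let $\Sigma$ be an open subset of $\partial\Omega\setminus\overline{\Gamma_D}$ near which $\Omega$ coincides with the half space $\{x_d>0\}$. The contact boundary $\Gamma_C$ is nonempty and open, with $\overline{\Gamma_C}\subset\Sigma$. If $d=2$ it is an interval. The rest of the boundary is traction free. Vectors are written $v=(v_t,v_d)$ with $v_t\in\R^{d-1}$.

Given $f\in L^2(\Omega)^d$ and $\mu>0$, we seek $u\in V$ and a contact force $\lambda=(q,p)$, which is a measure on $\overline{\Gamma_C}$, such that
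\begin{equation}\label{equil}
a(u,v)=(f,v)_\Omega+\langle\lambda,v\rangle\qquad\forall v\in V
\end{equation}
and, on $\overline{\Gamma_C}$,
\begin{equation}\label{law}
u_d\ge0,\quad p\ge0,\quad u_d\,p=0,\qquad |q|\le\mu p,\quad u_t\cdot q=-\mu|u_t|\,p .
\end{equation}
The pressure $p$ belongs to $H^{-1/2}$, so it does not charge sets of zero capacity, and traces are read through their quasi-continuous representatives. This is the usual weak formulation, written pointwise.

The problem goes back to Duvaut and Lions \cite{DL}. Existence for small $\mu$ was proved by Ne\v{c}as, Jaru\v{s}ek and Haslinger \cite{NJH} for a strip and later for more general bodies, see \cite{EJK}. Ballard and Iurlano \cite{BI} obtained existence for all $\mu$ in plane isotropic elasticity. Hild \cite{Hi} gave examples with several solutions for large $\mu$. For small $\mu$, Renard \cite{Re} proved that a solution is the only one if its slip direction satisfies a regularity condition, and the error estimate of \cite{HR} assumes such a condition. Whether smallness of $\mu$ alone gives uniqueness has, to our knowledge, remained open in both dimensions; see \cite{EJK,CHR}.

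\subsection{The finite element method}

Let $V_h\subset V$ consist of the continuous piecewise affine fields on a shape regular, quasi-uniform mesh of size $h$ that resolves $\Gamma_C$. With $n$ the outward normal and $\gamma=\gamma_0h$, put
\[
P_\gamma v=v-\gamma\sigma(v)n,\qquad
\cC(b)=\bigl(\Pi_{\mu[-b_d]_+}b_t,\ -[-b_d]_+\bigr),
\]
where $[s]_+=\max(s,0)$ and $\Pi_r$ is the projection onto the closed ball of radius $r$ about the origin. The conditions \eqref{law} are equivalent to $\lambda=-\gamma^{-1}\cC(u-\gamma\lambda)$. Substituting $\sigma(u_h)n$ for $\lambda$ on the right gives the multiplier free, or Nitsche, method: find $u_h\in V_h$ such that
\begin{equation}\label{FEM}
A_h(u_h;v):=a_\gamma(u_h,v)+\gamma^{-1}\langle\cC(P_\gamma u_h),P_\gamma v\rangle=(f,v)_\Omega\qquad\forall v\in V_h .
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\Gamma_C)$ and $a_\gamma(u,v)=a(u,v)-\gamma\langle\sigma(u)n,\sigma(v)n\rangle$. We fix $\gamma_0>0$ so small that $a_\gamma(v,v)\ge\frac12a(v,v)$ on $V_h$.

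The known uniqueness results for discrete Coulomb friction require $\mu\lesssim h^{1/2}$. This goes back to Haslinger \cite{Ha} for mixed methods; for \eqref{FEM} see Chouly, Hild, Lleras and Renard \cite{CHLR}. Such a condition says nothing in the limit $h\to0$.

\subsection{Summary of main results and outline}

Section 2 contains preliminary material. The three main results are as follows.
\begin{itemize}
\item If $d=2$, there is $\mu_0>0$ such that \eqref{equil}--\eqref{law} has at most one solution for every $\mu\le\mu_0$ and every $f$ (Theorem \ref{thm:2d}, Section 3). No regularity of the solutions or of their contact sets is assumed.
\item If $d=3$, then for every $\mu>0$ there is $f\in C^\infty(\overline\Omega)^3$ with two solutions (Theorem \ref{thm:3d}, Section 4).
\item If $d=3$, the method \eqref{FEM} on a uniform mesh can have several solutions already for $\mu\simeq h^{1/2}$ (Theorem \ref{thm:fem}, Section 5).
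\end{itemize}
In the plane, we test with a holomorphic weight adapted to the two solutions, which cancels the friction term. In space, a pressure wave can be generated by tangential forces that are orthogonal to the slip. These forces do almost no work, while the friction caused by the pressure does.

\section{Technical results}

Let $\cN$ map a surface force on the half space to the surface displacement. We use the formulas of Flamant, Boussinesq and Cerruti \cite[Chapters 2 and 3]{Jo}. For $d=2$,
\begin{equation}\label{N2}
\cN(q,p)=(1-\nu)\,(Iq-\beta Sp,\ Ip+\beta Sq),
\end{equation}
where $I$ and $S$ are the convolutions with $-\frac1\pi\log|x|$ and $\frac12\sgn x$. For $d=3$, $\cN$ is the convolution with a matrix kernel that is homogeneous of degree $-1$ and smooth away from the origin. In this case $I=(-\Delta)^{-1/2}$ denotes the convolution with $1/(2\pi|x|)$. For compactly supported $\phi,p,q_0$ with $\dv q_0=0$,
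\begin{equation}\label{N3}
\bigl(\cN(\nabla\phi,p)\bigr)_3=(1-\nu)(Ip+\beta\phi),\qquad \cN(q_0,0)=(Iq_0,0).
\end{equation}
For $\lambda\in H^{-1/2}$ with compact support in $\Sigma$, define $w[\lambda]\in V$ by $a(w[\lambda],v)=\langle\lambda,v\rangle$ for all $v\in V$.

\begin{lem}\label{lem:local}
On $\Sigma$ we have $w[\lambda]=\cN\lambda+\cR\lambda$, where $\cR$ has a kernel in $C^\infty(\Sigma\times\Sigma)$.
\end{lem}
\begin{proof}
Fix a compact set $K\subset\Sigma$. Let $\chi$ be a cutoff function equal to one near $K$, supported where $\Omega$ agrees with the half space and away from $\Gamma_D$. Let $E_y$ be the half space displacement due to a point force at $y\in K$. Then $\chi E_y$ solves the equations of the body with this force, up to volume and surface residuals. These are supported in $\supp\nabla\chi$ and are smooth in $(x,y)$. The correction in $V$ that removes them depends smoothly on $y$, and it is smooth up to $\Sigma$ by boundary regularity for the traction problem.
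\end{proof}

\begin{lem}\label{lem:diff}
Let $(u^i,\lambda^i)$, $i=1,2$, satisfy \eqref{law} with integrable $\lambda^i$. Then $w=u^1-u^2$ and $(q,p)=\lambda^1-\lambda^2$ satisfy, almost everywhere,
\[
p\,w_d\le0,\qquad q\cdot w_t\le\mu|p|\,|w_t| .
\]
\end{lem}
\begin{proof}
We have $p\,w_d=-p^1u^2_d-p^2u^1_d$ and $q\cdot w_t\le-\mu(p^1-p^2)(|u^1_t|-|u^2_t|)$.
\end{proof}

In $\R^2$ we write $r=|x|$, and $e_r,e_\varphi$ for the polar unit vectors.

\begin{lem}\label{lem:osc}
Let $d=3$, $\chi\in C_c^\infty(\R^2\setminus\{0\})$, and let $g$ be a trigonometric polynomial with zero mean. Let $\tilde g$ arise from $g$ on replacing $\cos j\theta$ by $-\sin j\theta$ and $\sin j\theta$ by $\cos j\theta$. Put $p_N=\chi\,g(Nr)$. Then, locally uniformly as $N\to\infty$,
\[
Ip_N\to0,\qquad \nabla Ip_N-\chi\,\tilde g(Nr)\,e_r\to0 .
\]
\end{lem}
\begin{proof}
The $p_N$ are bounded and tend weakly to zero, so the $Ip_N$ are equicontinuous and tend to zero. Next, $\nabla I$ is the principal value convolution with $-y/(2\pi|y|^3)$. Split this kernel smoothly at $|y|\simeq L/N$.

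We have $p_N=N^{-1}\dv(\chi g_1(Nr)e_r)+O(N^{-1})$, where $g_1'=g$. After an integration by parts, the outer part is therefore $O(L^{-1}+N^{-1}\log N)$.

In the inner part put $y=z/N$. For fixed $L$, the function $z\mapsto p_N(x-z/N)$ differs from the plane wave $\chi(x)g(N|x|-e_r\cdot z)$ by $o(1)$ in $C^1$, uniformly in $x$. The full transform of this plane wave is $\chi(x)\tilde g(N|x|)e_r$, and its outer part is $O(L^{-1})$. Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\section{Uniqueness in two dimensions}

In this section $d=2$. We first show that the contact pressure of every solution is a function.

\begin{lem}[Integrability of the pressure]\label{lem:reg}
If $\mu\le1/5$, every solution of \eqref{equil}--\eqref{law} has $\lambda\in L^{3/2}(\Gamma_C)^2$.
\end{lem}
\begin{proof}
Since $|q|\le\mu p$, it suffices to treat $p$, and we may assume $p\ne0$. The displacement caused by $f$ alone is $H^2$ near $\overline{\Gamma_C}$. By Lemma \ref{lem:local} and \eqref{N2}, near $\overline{\Gamma_C}$,
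\[
v:=\frac{u_2}{1-\nu}=Ip+\beta Sq+v_0,\qquad g:=v_0'\in H^{1/2}\subset L^{16}.
\]
The measure $p$ has no atoms, so $Sq$ is continuous. The right hand side is lower semicontinuous, and it is the quasi-continuous representative. As $v=0$ holds $p$-almost everywhere, $v\le0$ on $E=\supp p$. Also $v\geq0$ almost everywhere on the convex hull $[s_0,s_1]$ of $E$, and $s_0<s_1$.

On each component of $[s_0,s_1]\setminus E$, the function $Sq$ is constant, and $Ip$ is convex and continuous up to the endpoints. Hence $v$ vanishes at both endpoints and is nonnegative between them. Comparing $(Ip)'(x)$ with the slopes of the chords from $x$ to the endpoints gives $|(Ip)'|\le g^*$, where $g^*\in L^{16}$ is the uncentred maximal function of $g\mathbf 1_{[s_0,s_1]}$. Since $v=0$ almost everywhere on $E$, we obtain $v\in W^{1,16}(s_0,s_1)$. Thus, in the sense of distributions on $(s_0,s_1)$,
\[
(Ip)'=-\beta q+\ell,\qquad \ell\in L^{16}.
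\]

The function $F(\zeta)=\frac1\pi\int(y-\zeta)^{-1}\,dp(y)$ has $\im F>0$ in the upper half plane, and its boundary distribution is $(Ip)'+ip$. By Fatou's theorem, its boundary values satisfy
\[
|\re F|\le\tfrac15\im F+|\ell|\quad\text{a.e. on }(s_0,s_1).
\]
Moreover $F>0$ on $(-\infty,s_0)$ and $F<0$ on $(s_1,\infty)$. Extend $\ell$ by zero, and let $G$ be holomorphic with real part equal to the Poisson integral of $1+(11|\ell|)^{16}$. Then $F_1=iG^{1/16}$ satisfies $|\re F_1|\le\frac1{10}\im F_1$, and $|\ell|\le\frac1{10}\im F_1$ on the boundary. So $\Phi=F+F_1$ has $\im\Phi>0$, and almost everywhere
\[
\arg\Phi\in[0,\tfrac\pi2+\tfrac15]\ \text{ on }(-\infty,s_1),\qquad
\arg\Phi\in[\tfrac\pi2-\tfrac15,\pi]\ \text{ on }(s_0,\infty).
\]
The function $\arg\Phi$ is bounded and harmonic, and $\frac\pi2+\frac15<\frac{2\pi}3$. In a small half disc about any real point, it therefore takes values in an interval of length less than $2\pi/3$. There $|\Phi|^{3/2}\le C\re(e^{i\theta}\Phi^{3/2})$ for a suitable constant $\theta$, and the right hand side is a positive harmonic function. It follows that $\im F(\cdot+iy)\le|\Phi(\cdot+iy)|$ is bounded in $L^{3/2}_{\rm loc}$ as $y\to0$. Its weak limit is $p$.
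\end{proof}

Functions on the unit circle $\T$ are identified with their harmonic extensions to the unit disc $\D$. We write $\Lambda$ for the outward normal derivative and a prime for the angular derivative. The symbols $\int$ and $\iint$ denote integration over $\T$ and $\D$.

The weights below have a small argument, like those of Helson and Szeg\H{o} \cite[Chapter IV]{Ga}. They act as a positive solution of an adjoint problem, a familiar device for operators in nondivergence form.

\begin{lem}[The weight]\label{lem:weight}
Let $k,m\in C^\infty(\T)$ with $k>0$ and $|m|\le1$, and let $\mu$ be smaller than an absolute constant. There are real $\omega,\psi\in C^\infty(\overline\D)$ such that $Z=\omega-i\beta\psi$ is holomorphic, $\omega>0$ and $|\psi|\le\mu\omega$ on $\overline\D$, and
\begin{equation}\label{robin}
(1-\beta^2)\Lambda\psi=k(\mu m\omega-\psi)\quad\text{on }\T .
\end{equation}
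With $C$ independent of $k$, $m$ and $\mu$,
\begin{equation}\label{wbounds}
\|\omega-1\|_{L^3(\T)}+\|\psi\|_{L^3(\T)}\le C\mu,\qquad
\omega\ge\cos\mu\,\Bigl(\frac{1-r}2\Bigr)^{\mu}\quad\text{in }\D .
\end{equation}
\end{lem}
\begin{proof}
The Cauchy--Riemann equations read
\begin{equation}\label{CR}
\omega'=\beta\Lambda\psi,\qquad\Lambda\omega=-\beta\psi' .
\end{equation}
They determine $\omega$ from $\psi$ and the number $\omega(0)$. As an equation for $(\omega(0),\psi)\in\R\times H^1(\T)$ with values in $L^2(\T)$, \eqref{robin} is Fredholm of index one. So it has a nontrivial solution, which is smooth by bootstrapping. By \eqref{robin} and \eqref{CR},
\begin{equation}\label{ode}
\omega'=\frac{k}{1-\beta^2}\,(\mu\beta m\omega+\im Z)\quad\text{on }\T .
\end{equation}

We claim that $|\im Z|\le\mu\beta|\omega|$ on $\overline\D$. If $Z$ is constant, this follows from \eqref{ode}. Otherwise, after a change of sign, suppose that $\im Z>\mu\beta|c|$ somewhere on a level set $\{\omega=c\}$. Let $\zeta_0$ maximize $\im Z$ on this compact set. By the open mapping theorem $\zeta_0\in\T$, and \eqref{ode} gives $\omega'(\zeta_0)>0$. In particular the angular derivative $Z'$ is nonzero at $\zeta_0$, so $Z$ extends to a local diffeomorphism. The curve $s\mapsto Z^{-1}(Z(\zeta_0)+is)$ has tangent $-\zeta_0/Z'$ at $s=0$. The outward component of this tangent is $-\omega'/|Z'|^2<0$. Thus the curve enters $\D$, which contradicts maximality.

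Hence $Z(\D)$ lies in one of two opposite sectors, and we may assume $\omega>0$ in $\D$ and $\omega(0)=1$. At a zero of $\omega$ on $\T$ we would have $\omega'=0$, and so $\psi'=0$ since $|\psi|\le\mu\omega$. Then $\Lambda\omega=0$, contrary to Hopf's lemma.

The M.~Riesz theorem gives $\|\omega-1\|_{L^3}\le C\|\psi\|_{L^3}\le C\mu\|\omega\|_{L^3}$, which implies the first bound in \eqref{wbounds}. Since $|\arg Z|\le\mu$, the Schwarz formula for $\log Z$ gives $\log|Z|\ge-\frac{2\mu}\pi\log\frac{1+r}{1-r}$. This implies the second bound.
\end{proof}

For $z=(z_1,z_2)$ on $\T$ put
\[
\cL z=(\Lambda z_1-\beta z_2',\ \Lambda z_2+\beta z_1'),\qquad
\cQ(z)=|\nabla z|^2+2\beta\,\nabla z_2\wedge\nabla z_1\ge(1-\beta)|\nabla z|^2 .
\]
Since $\int f_1f_2'=\iint\nabla f_1\wedge\nabla f_2$, we have $\langle\cL z,z\rangle=\iint\cQ(z)$.

\begin{lem}[Weighted energy estimate]\label{lem:energy}
Let $z\in W^{1,3/2}(\T)^2$ and $\cL z=(q,p)+\kappa$ with $\kappa$ bounded. Assume that $pz_2\le0$ and $qz_1\le\mu|p||z_1|$ almost everywhere. Then, for small $\mu$ and with $C=C(\beta)$,
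\begin{equation}\label{energy}
(1-C\mu)\iint\Bigl(\frac{1-r}2\Bigr)^{\mu}\cQ(z)\le\int z\cdot\kappa+C\mu\|z\|_{L^2}\|\kappa\|_{L^\infty}.
\end{equation}
\end{lem}
\begin{proof}
Note that $z$ is continuous and belongs to $H^{1/2}$, and that $q,p\in L^{3/2}$. Put $m=\sgn(pz_1)$. Put $k=|p|/|z_2|$ where $z_2\ne0$, and $k=\infty$ on $E=\{z_2=0\}$. Choose smooth $m_j,k_j$ with
\[
|m_j|\le1,\quad m_j\to m\text{ a.e.},\qquad 0<k_j\le j,\quad\|k_j-\min(k,j)\|_{L^{3/2}}\le1/j .
\]
Then
\begin{equation}\label{kj}
p+k_jz_2\to p\mathbf 1_E\ \text{ in }L^{3/2},\qquad k_j/j\to\mathbf 1_E\ \text{ in measure}.
\end{equation}
Let $\omega,\psi$ be the weights of Lemma \ref{lem:weight} for $k_j,m_j$; we suppress their index $j$.

\emph{Step 1: an identity.} Green's formula and \eqref{CR} give
\begin{align*}
\int\omega z_1\Lambda z_1-\beta\int\psi z_1z_1'&=\iint\omega|\nabla z_1|^2,\\
\int\omega z_2\Lambda z_2&=\iint\omega|\nabla z_2|^2+\iint z_2\nabla\omega\cdot\nabla z_2,\\
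\beta\int\omega(z_2z_1'-z_1z_2')&=2\beta\iint(\omega\nabla z_2+z_2\nabla\omega)\wedge\nabla z_1+\beta^2\int z_1z_2\Lambda\psi,\\
-\int\psi z_1\Lambda z_2&=\iint(z_2\nabla\psi-\psi\nabla z_2)\cdot\nabla z_1-\int z_1z_2\Lambda\psi .
\end{align*}
These hold for smooth $z$, and hence for our $z$ by density. Their sum is
\begin{equation}\label{identity}
\int\bigl(\omega\,z\cdot\cL z-\psi z_1(\cL z)_2\bigr)=\iint\omega\cQ(z)+\mathcal E-(1-\beta^2)\int z_1z_2\Lambda\psi .
\end{equation}
Because $|\nabla\omega|=\beta|\nabla\psi|$ and $|\psi|\le\mu\omega$, the remainder satisfies
\[
|\mathcal E|\le\mu\iint\omega|\nabla z|^2+C\iint|z_2||\nabla\psi||\nabla z| .
\]

\emph{Step 2: a Hardy inequality.} Let $H=\iint z_2^2|\nabla\psi|^2/\omega$. Test $\Delta\psi=0$ with $z_2^2\psi/\omega$ and use $\nabla\omega\cdot\nabla\psi=0$. By \eqref{robin},
\[
H+2\iint z_2\frac\psi\omega\nabla\psi\cdot\nabla z_2=\int z_2^2\frac\psi\omega\Lambda\psi\le C\mu^2\int\omega k_jz_2^2 .
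\]
Thus $H\le C\mu^2\bigl(\iint\omega|\nabla z|^2+\int\omega k_jz_2^2\bigr)$. By \eqref{kj} and \eqref{wbounds}, $\int\omega k_jz_2^2=\int\omega|pz_2|+o(1)$ as $j\to\infty$. Therefore
\begin{equation}\label{Ebound}
|\mathcal E|\le C\mu\Bigl(\iint\omega\cQ(z)+\int\omega|pz_2|\Bigr)+o(1).
\end{equation}

\emph{Step 3: the friction term.} By the hypotheses and \eqref{wbounds}, the left hand side of \eqref{identity} is at most
\[
\int(\mu m\omega-\psi)z_1p-\int\omega|pz_2|+B,
\]
where $B$ is the right hand side of \eqref{energy}. Put $y_j=\mu m_j\omega-\psi$. Using \eqref{robin} we get
\begin{equation}\label{almost}
\iint\omega\cQ(z)+\int\omega|pz_2|\le|\mathcal E|+B+\int z_1y_j(p+k_jz_2)+\mu\int(m-m_j)\omega z_1p .
\end{equation}
The last integral tends to zero, since $\omega$ is bounded in $L^3$. The functions $y_j$ are also bounded in $L^3$, and
\[
(k_j/j)\,y_j=(1-\beta^2)\Lambda\psi/j\to0
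\]
in the sense of distributions. By \eqref{kj}, $\mathbf 1_Ey_j\to0$ weakly in $L^3$, and so $\int z_1y_j(p+k_jz_2)\to0$. Now insert \eqref{Ebound} in \eqref{almost}, absorb, use the lower bound for $\omega$ in \eqref{wbounds}, and let $j\to\infty$.
\end{proof}

\begin{thm}[Uniqueness]\label{thm:2d}
Let $d=2$. There is $\mu_0>0$, depending only on $\Omega$, $\Gamma_D$, $\Gamma_C$ and $\nu$, such that \eqref{equil}--\eqref{law} has at most one solution for every $\mu\le\mu_0$ and every $f\in L^2(\Omega)^2$.
\end{thm}
\begin{proof}
After a dilation, $\Gamma_C$ has length at most one, and we regard it as an arc of $\T$. The inverses of $\Lambda$ and of the angular derivative on functions with zero mean have the kernels $-\frac1\pi\log|2\sin(x/2)|$ and $\frac12\sgn x-\frac x{2\pi}$. These differ from the kernels of $I$ and $S$ by functions that are smooth for $|x|<2\pi$. With the periodic kernels,
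\[
\cL(Iq-\beta Sp,\ Ip+\beta Sq)=(1-\beta^2)(q,p)
\]
up to mean values. Lemma \ref{lem:local} and a cutoff therefore give an operator $\mathcal M$ of order $-1$ on $\T$ and an operator $\cK$ with smooth kernel such that $\cL\mathcal M=\mathrm{Id}+\cK$ and
\[
\mathcal M\lambda=c\,w[\lambda]\ \text{ near }\overline{\Gamma_C}\quad\text{whenever }\supp\lambda\subset\overline{\Gamma_C}.
\]
Here $c=(1-\nu)^{-1}(1-\beta^2)^{-1}$. In particular
\begin{equation}\label{pos}
\langle\lambda,\mathcal M\lambda\rangle=c\,a(w[\lambda],w[\lambda])>0
\end{equation}
for every nonzero $\lambda\in H^{-1/2}$ supported in $\overline{\Gamma_C}$.

Suppose that there are $\mu_n\to0$ and loads $f_n$ with two distinct solutions. Let $\lambda_n\neq0$ be the difference of their contact forces, normalized so that $\|\lambda_n\|_{H^{-1}(\T)}=1$. The displacements differ by the corresponding multiple of $w[\lambda_n]$. By Lemmas \ref{lem:reg} and \ref{lem:diff}, we may apply Lemma \ref{lem:energy} to $z_n=\mathcal M\lambda_n$ with $\kappa=\cK\lambda_n$. Since $\|z_n\|_{L^2}$ and $\|\cK\lambda_n\|_{L^\infty}$ are bounded,
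\begin{equation}\label{seq}
(1-C\mu_n)\iint\Bigl(\frac{1-r}2\Bigr)^{\mu_n}\cQ(z_n)\le\int z_n\cdot\cK\lambda_n+C\mu_n .
\end{equation}
For $\mu_n\le1/2$ the integral on the left controls the $H^{1/4}(\T)$ seminorm of $z_n$. Hence $\lambda_n=\cL z_n-\cK\lambda_n$ is bounded in $H^{-3/4}$. A subsequence converges in $H^{-1}$ to some $\lambda$ of norm one, supported in $\overline{\Gamma_C}$, and then $z_n\to z=\mathcal M\lambda$ in $L^2$. Fatou's lemma in \eqref{seq} gives $\iint\cQ(z)\le\int z\cdot\cK\lambda$. Thus $z\in H^{1/2}$, $\lambda\in H^{-1/2}$ and
\[
\langle\lambda,z\rangle=\langle\cL z,z\rangle-\langle\cK\lambda,z\rangle\le0 ,
\]
which contradicts \eqref{pos}.
\end{proof}

\begin{rem}
The friction law entered only through $|q|\le\mu p$ and Lemma \ref{lem:diff}. The theorem therefore also holds for a variable coefficient $0\le\mu(x)\le\mu_0$. It holds as well for the incremental problem, where $u_t$ in \eqref{law} is replaced by its increment over a given previous state.
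\end{rem}

\section{Non-uniqueness in three dimensions}

In this section $d=3$ and $\mu>0$ is arbitrary. As in the examples of Hild \cite{Hi}, we first find the difference of two solutions, and choose the load afterwards.

A ring is a set $\{r_1\le r\le r_2\}\subset\R^2$. Let $A_j=\{|r-6|\le j\}$ for $j=1,\dots,5$, and let $D$ be a closed disc about the origin with $A_5\subset\inter D$. For smooth fields $w$ and $\lambda=(q,p)$ on $D$ we consider the following conditions.
\begin{enumerate}
\item[(C1)] On $A_4$ we have $w_3=0$ and $w_t\ne0$. There we put $e=w_t/|w_t|$, $\tau=q\cdot e$ and $\eta=-q\cdot e^\perp$, where $e^\perp$ is $e$ rotated by $\pi/2$.
\item[(C2)] On $D\setminus A_3$ we have $w_3\le0$ and $|q|\le\mu p$.
\item[(C3)] There is a finite union $B\subset\inter A_1$ of disjoint rings such that $\tau<-\mu p$ on $B$, and $\tau<\mu p$ on the closure of $A_4\setminus B$.
\item[(C4)] Each circle of $\partial B$ is the middle circle of a ring $T\subset A_1$, and these rings are disjoint. On $T$ we have $-\tau>\mu|p|+|\eta|$. Moreover $\eta>0$ on the circle of $\partial T$ that lies in $B$, and $\eta<0$ on the other one.
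\end{enumerate}

\begin{lem}[Splitting into two states]\label{lem:split}
Assume (C1)--(C4). There are smooth pairs $(u^i,\lambda^i)$, $i=1,2$, on $D$ that satisfy \eqref{law}, with $u^1-u^2=w$ and $\lambda^1-\lambda^2=\lambda$. Outside $A_4$ we have $u^1=0$ and $\lambda^2=0$.
\end{lem}
\begin{proof}
On $A_4$ we use two types of splitting, each with a parameter function $\varpi\ge0$:
\begin{align*}
\text{type 1:}&\quad u^1=0,\quad u^2=-w,\quad\lambda^2=\varpi\,(\mu e,1),\quad\lambda^1=\lambda^2+\lambda;\\
\text{type 2:}&\quad u^2=0,\quad u^1=w,\quad\lambda^1=\varpi\,(-\mu e,1),\quad\lambda^2=\lambda^1-\lambda.
\end{align*}
They satisfy \eqref{law} precisely when $|q+\mu\varpi e|\le\mu(\varpi+p)$ and $|q+\mu\varpi e|\le\mu(\varpi-p)$, respectively. The function $\mu\varpi-|q+\mu\varpi e|$ is nondecreasing in $\varpi$ and tends uniformly to $-\tau$. So for either type the admissible values of $\varpi$ at a point form an interval. By (C3), a large constant $\varpi_0$ is admissible for type 2 on $B$, and for type 1 on the closure of $A_4\setminus B$.

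We now connect the two types across a ring $T$ of (C4). Choose $\epsilon>0$ such that $-\tau>\mu|p|+|\eta|+\epsilon$ on $T$ and $|\eta|>\epsilon$ on $\partial T$. Let $\ell$ be the convolution of $[s]_+$ with an even mollifier supported in $[-\epsilon,\epsilon]$, and put $\ell_\pm=\ell(\pm\eta)\geq 0$. Then
\[
\ell_+-\ell_-=\eta,\qquad0<\ell_++\ell_-\le|\eta|+\epsilon,\qquad\ell_\pm=0\ \text{ where }\pm\eta\le-\epsilon .
\]
For $0\le\alpha\le-\tau$ put
\[
q^1=-\alpha e+\ell_-e^\perp,\qquad q^2=(-\tau-\alpha)e+\ell_+e^\perp ,
\]
so that $q^1-q^2=q$. The quantity $|q^1|-|q^2|$ has positive derivative in $\alpha$ on $(0,-\tau)$. It is less than $-\mu|p|$ at $\alpha=0$ and greater than $\mu|p|$ at $\alpha=-\tau$. Hence it equals $\mu p$ for a unique $\alpha\in(0,-\tau)$, which is a smooth function on $T$. With $\Delta=\alpha\ell_++(-\tau-\alpha)\ell_->0$, set
\[
p^i=|q^i|/\mu,\qquad u^i_3=0,\qquad u^1_t=-|w_t|\,\ell_+q^1/\Delta,\qquad u^2_t=-|w_t|\,\ell_-q^2/\Delta .
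\]
These fields are smooth and satisfy \eqref{law}. Also $p^1-p^2=p$ and $u^1_t-u^2_t=|w_t|e=w_t$.

Near the circle of $\partial T$ in $B$ we have $\ell_-=0$, and this splitting is of type 2. Near the other circle $\ell_+=0$, and it is of type 1. In both places we pass to the value $\varpi_0$ by a smooth convex combination of admissible values. Finally, by (C2), $\varpi=0$ is admissible for type 1 on $A_4\setminus A_3$. We pass to this value there and keep $u^1=0$, $\lambda^2=0$ on $D\setminus A_4$, where \eqref{law} holds by (C2).
\end{proof}

For $j=1,2,4$, fix radial cutoff functions $0\le\chi_j\le1$ with $\chi_j=1$ on $A_j$ and $\supp\chi_j\subset\inter A_{j+1}$.

\begin{lem}[A difference in the half space]\label{lem:half}
There are a disc $D$ and $\lambda=(q,p)\in C_c^\infty(\inter D)^3$ such that $\lambda$ and $w=\cN\lambda$ satisfy (C1)--(C4). More precisely than (C2),
\begin{equation}\label{strict}
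\begin{gathered}
w_3=(1-\nu)(1-\chi_4)Ip\quad\text{and}\quad Ip<0\quad\text{on }D,\\
|q|<\mu p\ \text{ on }A_5\setminus\inter A_3,\qquad q=0\ \text{ and }\ p\ge0\ \text{ outside }A_5 .
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
For $p\in C_c^\infty(\R^2)$ let $\lambda[p]=(-\beta^{-1}\nabla(\chi_4Ip),\,p)$. By \eqref{N3},
\[
(\cN\lambda[p])_3=(1-\nu)(1-\chi_4)Ip .
\]
This is unchanged if we add a tangential force $b(r)e_\varphi$, since such a field is divergence free.

\emph{Step 1: a background pressure.} Take a nonzero $\psi\le0$ in $C_c^\infty(\inter A_1)$. Then $p_*=(-\Delta)^{1/2}\psi$ is smooth, is $O(r^{-3})$, and is positive outside $\supp\psi$. Let $\bar p$ be $p_*$ multiplied by a smooth cutoff that falls from one to zero between $r=R$ and $r=2R$. Then $I\bar p=\psi-I(p_*-\bar p)<0$ everywhere, and $I\bar p\to\psi$ in $C^1(A_5)$ as $R\to\infty$. Fix $R$ so large that $\lambda[\bar p]=(\bar q,\bar p)$ satisfies
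\begin{equation}\label{back}
|\bar q|<\mu\bar p\quad\text{on }A_5\setminus\inter A_1 .
\end{equation}
Let $D=\{r\le3R\}$.

\emph{Step 2: a wave.} In the notation of Lemma \ref{lem:osc}, let
\[
g=-\cos\theta+\tfrac14(\sin\theta-\sin3\theta),\qquad\tilde g=\sin\theta\,(1+\tfrac12\sin2\theta).
\]
Then $\tilde g$ has the sign of $\sin\theta$, while $\int_\pi^{2\pi}g=-\frac13$. Put $C_*=\max(2\mu|g|+|\tilde g|/\beta)$. There are $\theta_0\in(0,\pi/4)$ and $k\in C_c^\infty(\pi/2,5\pi/2)$ such that
\begin{equation}\label{k}
\begin{gathered}
k\le-2\mu g\ \text{ on }[\pi,2\pi],\qquad k\le0\ \text{ outside }(\pi,2\pi),\\
k\le-C_*\ \text{ within distance }\theta_0\text{ of }\pi\text{ and of }2\pi,\qquad k_0:=\frac1{2\pi}\int k>0 .
\end{gathered}
\end{equation}
Indeed, take $k=-2\mu gk_1-2C_*k_2$ with cutoff functions $k_1,k_2$. The first is supported in $(\pi,2\pi)$ and equals one on $[\pi+\theta_0,2\pi-\theta_0]$. The second equals one within distance $\theta_0$ of $\pi$ and $2\pi$, and vanishes beyond distance $2\theta_0$. Then $\int k=2\mu/3+O(\theta_0)$.

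Let $J_N$ be the set of integers $j$ for which the ring $\{\pi/2\le Nr-2\pi j\le5\pi/2\}$ lies in $A_1$. For $\delta>0$ define
\begin{gather*}
p_N=\chi_1g(Nr),\qquad K_N=\sum_{j\in J_N}k(Nr-2\pi j),\\
b_N=\mu p_N+K_N-\delta\chi_2,\qquad\lambda_N=\lambda[p_N]+(b_Ne_\varphi,0).
\end{gather*}
By Lemma \ref{lem:osc}, the tangential part of $\lambda_N$ is
\begin{equation}\label{qN}
q_N=-\beta^{-1}\chi_1\tilde g(Nr)\,e_r+b_Ne_\varphi+o(1),
\end{equation}
uniformly as $N\to\infty$. So the $\lambda_N$ are bounded, supported in $A_5$, and converge weakly to $(b_\infty e_\varphi,0)$ with $b_\infty=k_0\mathbf 1_{A_1}-\delta\chi_2$. The kernel of $\cN$ is locally integrable. By equicontinuity and \eqref{N3},
\[
\cN\lambda_N\to(I(b_\infty e_\varphi),0)=(W(r)e_\varphi,0)\quad\text{uniformly on }D .
\]
For $\delta=0$ and $r>0$,
\[
W(r)=\frac{k_0}{2\pi}\int_5^7\int_{-\pi}^\pi\frac{s\cos\varphi\,d\varphi\,ds}{(r^2+s^2-2rs\cos\varphi)^{1/2}}>0 .
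\]
Fix $\delta>0$ so small that $W>0$ on $A_4$.

\emph{Step 3: verification.} Let $\lambda=\lambda_N+\epsilon\lambda[\bar p]$. We take first $\epsilon$ small and then $N$ large. On $A_4$ we have $w_3=0$ and $w_t=We_\varphi+O(\epsilon)+o(1)$, where $O(\epsilon)$ is uniform in $N$. This gives (C1). Up to errors $O(\epsilon)+o(1)$ we have $e=e_\varphi$ and $e^\perp=-e_r$, and hence, by \eqref{qN}, on $A_2$,
\[
p=\chi_1g(Nr),\qquad\tau=\mu\chi_1g(Nr)+K_N-\delta,\qquad\eta=-\beta^{-1}\chi_1\tilde g(Nr).
\]
Let $B$ be the union over $j\in J_N$ of the rings $\{\pi\le Nr-2\pi j\le2\pi\}$. Let the rings $T$ be given by $|Nr-2\pi j-\pi|\le\theta_0$ and $|Nr-2\pi j-2\pi|\le\theta_0$. By \eqref{k}, the inequalities for $\tau$ in (C3) and (C4) hold on $A_2$, with margin $\delta$ before the errors are added. On $\partial T$ we have $|\tilde g(Nr)|\ge\frac12\sin\theta_0$, and $\tilde g(Nr)<0$ on the circle in $B$. This gives the signs in (C4). We now fix $\epsilon$.

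Outside $\inter A_2$ we have $p=\epsilon\bar p$ and $q=-\delta\chi_2e_\varphi+\epsilon\bar q+o(1)$. As $e\cdot e_\varphi>0$, \eqref{back} gives $\tau\le\epsilon|\bar q|+o(1)<\mu p$ on $A_4\setminus\inter A_2$, which completes (C3). It also gives $|q|<\mu p$ on $A_5\setminus\inter A_3$, where $\chi_2=0$. Finally $Ip=\epsilon I\bar p+o(1)<0$ on $D$. This proves \eqref{strict}, and with it (C2).
\end{proof}

\begin{thm}[Non-uniqueness]\label{thm:3d}
Let $d=3$. For every $\mu>0$ there is $f\in C^\infty(\overline\Omega)^3$ for which \eqref{equil}--\eqref{law} has two distinct solutions. Both are $C^\infty$ near $\overline{\Gamma_C}$, and both contact forces belong to $C_c^\infty(\Gamma_C)^3$.
\end{thm}
\begin{proof}
We may assume $0\in\Gamma_C$. Let $D$ and $\lambda$ be as in Lemma \ref{lem:half}, and let $\varrho>0$ be so small that $\varrho D\subset\Gamma_C$. For a force $\hat\lambda$ on $D$ put $\hat\lambda^\varrho(x)=\varrho^{-1}\hat\lambda(x/\varrho)$. By Lemma \ref{lem:local} and homogeneity,
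\[
w[\hat\lambda^\varrho](\varrho\,\cdot)=\cN\hat\lambda+\cR_\varrho\hat\lambda\quad\text{on }D,\qquad
\|\cR_\varrho\hat\lambda\|_{C^1(D)}\le C\varrho\|\hat\lambda\|_{L^1},
\]
where $\cR_\varrho$ has a smooth kernel. We take $\hat\lambda=\lambda+(\nabla\phi,0)$, where
\[
(1-\nu)\beta\,\phi=-\chi_4\,\bigl(\cR_\varrho(\lambda+(\nabla\phi,0))\bigr)_3 .
\]
For small $\varrho$ this equation is solved by contraction among the $C^1$ functions supported in $\supp\chi_4$. The solution is smooth and is $O(\varrho)$ in $C^1$. By \eqref{N3} and \eqref{strict}, $\hat w=\cN\hat\lambda+\cR_\varrho\hat\lambda$ satisfies
\[
\hat w_3=(1-\chi_4)\bigl((1-\nu)Ip+O(\varrho)\bigr)\quad\text{on }D .
\]
The pressure is unchanged. The tangential force changes by $O(\varrho)$ and only in $A_5$, and the tangential displacement changes by $O(\varrho)$. By \eqref{strict} and the strict inequalities in (C1), (C3) and (C4), the pair $(\hat w,\hat\lambda)$ satisfies (C1)--(C4) for small $\varrho$. Fix such a $\varrho$ and write $w=w[\hat\lambda^\varrho]\ne0$.

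The law \eqref{law} is invariant under separate positive scalings of $u$ and $\lambda$. Lemma \ref{lem:split} thus gives two states $(U^i,\lambda^i)$ on $\varrho D$ with $U^1-U^2=w$ and $\lambda^1-\lambda^2=\hat\lambda^\varrho$. The fields $U^1,\lambda^1,\lambda^2$ vanish outside a smaller disc $D'$, and we extend them by zero to $\Sigma$.

We have $w_3\le0$ on $\varrho D$, and $w$ is smooth on $\Sigma$. So there is $\ell\in C_c^\infty(\Sigma)$ with $\ell\ge0$, $\ell=0$ on $D'$, and $\ell\ge w_3$ on $\overline{\Gamma_C}$. Put $U=U^1+(0,\ell)$. Then $(U,\lambda^1)$ and $(U-w,\lambda^2)$ satisfy \eqref{law} on all of $\overline{\Gamma_C}$.

It remains to choose the load. Let
\[
u^1(x)=\chi(x_3)\bigl(U(x_1,x_2)+x_3\,U'(x_1,x_2)\bigr)
\]
in a thin collar over $\Sigma$, and $u^1=0$ elsewhere. Here $\chi$ is a cutoff function with small support that equals one near zero. On $\Sigma$, the traction $\sigma(u^1)n$ is $-\mathrm{diag}(1,1,1/\beta)\,U'$ plus tangential derivatives of $U$. Hence we can choose $U'\in C_c^\infty(\Sigma)^3$ such that $\sigma(u^1)n=\lambda^1$ on $\Sigma$. Then $(u^1,\lambda^1)$ satisfies \eqref{equil} with $f=-\dv\sigma(u^1)\in C^\infty(\overline\Omega)^3$. By the definition of $w$, so does $(u^1-w,\lambda^2)$.
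\end{proof}

\begin{rem}
The problem is positively homogeneous, so $f$ can be made arbitrarily small. Moreover, $t\mapsto tu^1$ and $t\mapsto tu^2$, with $u^2=u^1-w$, both solve the quasi-static problem, in which the friction law is imposed on the velocity. The load is $tf$ and the initial state is stress free. Uniqueness therefore also fails under monotone proportional loading, for every $\mu>0$.
\end{rem}

\begin{rem}
The load in Theorem \ref{thm:3d} depends on $\mu$. We do not decide whether a fixed load has a unique solution for all sufficiently small $\mu$. Neither Theorem \ref{thm:2d} nor Theorem \ref{thm:3d} covers curved contact boundaries or anisotropic materials.
\end{rem}

\section{Uniqueness of discrete solutions}

We first recall the known positive result \cite{CHLR}, with its short proof.

\begin{prop}\label{prop:fem}
The method \eqref{FEM} has a solution for every $\mu>0$. There is $c_1>0$, independent of $h$ and $f$, such that the solution is unique if $\mu\le c_1h^{1/2}$.
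\end{prop}
\begin{proof}
Since $\cC(b)\cdot b\ge0$, we have $A_h(v;v)\ge\frac12a(v,v)$. So the continuous map $v\mapsto A_h(v;\cdot)$ has Brouwer degree one on large balls, and a solution exists. For $b,b'\in\R^d$ put $s=|[-b_d]_+-[-b_d']_+|$. The projection $\Pi_r$ is monotone and $|\Pi_r-\Pi_{r'}|\le|r-r'|$. Hence
\[
(\cC(b)-\cC(b'))\cdot(b-b')\ge s^2-\mu s|b-b'|\ge-\tfrac14\mu^2|b-b'|^2 .
\]
The difference $w$ of two solutions therefore satisfies
\[
\tfrac12a(w,w)\le\frac{\mu^2}{4\gamma}\|P_\gamma w\|_{L^2(\Gamma_C)}^2\le C\mu^2h^{-1}a(w,w). \qedhere
\]
\end{proof}

For the converse we take the periodic layer $\Omega=(\R/\mathbb Z)^2\times(0,1)$, with $\Gamma_C=\{x_3=0\}$ and $\Gamma_D=\{x_3=1\}$. Proposition \ref{prop:fem} applies to it unchanged. The mesh consists of cubes of side $h=1/L$, each cut into the six Kuhn tetrahedra.

\begin{thm}[Sharpness of the mesh condition]\label{thm:fem}
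There are an integer $M$ and constants $c_2,\mu_1>0$, depending only on $\nu$ and $\gamma_0$, with the following property. If $L$ is a multiple of $M$ and $c_2h^{1/2}\le\mu\le\mu_1$, then \eqref{FEM} has at least two solutions for some $f\in V_h$.
\end{thm}
\begin{proof}
\emph{Step 1: a cell problem.} Rescale so that $h=1$ and $\gamma=\gamma_0$. Let $X\subset V_h$ consist of the fields with period $M$ in $x_1$ and period $1$ in $x_2$. These are the fields independent of $x_2$ that are piecewise affine on the Kuhn triangulation of $(\R/M\mathbb Z)\times(0,L)$. By averaging over mesh translations, a solution of \eqref{FEM} in $X$, with $f\in X$, is a solution in $V_h$. From now on all integrals are taken over one period in the $(x_1,x_3)$ plane.

We write $P_iv$ for the components of $P_\gamma v$, and $P_tv=(P_1v,P_2v)$. The intervals $(j,j+1)$ of the contact line are called cells. Each cell is the base of a triangle, and these triangles have distinct apexes. If $v$ vanishes on the contact line, then on each cell $P_\gamma v$ is $\gamma\,\mathrm{diag}(1,1,1/\beta)$ times the value at the apex. Hence every cellwise constant field equals $P_\gamma v$ for some $v\in X$.

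\emph{Step 2: a nonzero pressure response.} Put $\rho=M^{-2}$ and $\xi=2\pi/M$, assume $L\ge M^2$, and define
\[
J_0(w,v)=a_\gamma(w,v)+\gamma^{-1}\langle P_3w,P_3v\rangle+\gamma^{-1}\rho\langle P_1w,P_1v\rangle,\qquad\|v\|^2=J_0(v,v).
\]
Let $\eta$ be the cellwise mean of $\sin\xi x_1$. Let $y\in X$ solve
\begin{equation}\label{y}
J_0(y,v)=\langle\eta,P_1v\rangle\qquad\forall v\in X .
\end{equation}
The second component decouples, so $y_2=0$. Let $s=\pm1$ be the cellwise sign of the mean of $P_3y$. We claim that, for large $M$,
\begin{equation}\label{gain}
\langle P_3y,s\rangle\ge1 .
\end{equation}

In this step the constants do not depend on $M$ or $L$. The function $\eta$ has zero mean. The trace and Korn inequalities on the periodic box of height $M$ give $\langle\eta,P_1y\rangle\le CM\|y\|$, so that $\|y\|\le CM$.

Let $z$ be the decaying plane strain solution in the half plane with surface force $(0,0,\xi\cos\xi x_1)$. By \eqref{N2}, its boundary value is $(1-\nu)(-\beta\sin\xi x_1,0,\cos\xi x_1)$, and $|D^jz|\le C\xi^je^{-\xi x_3/2}$ for $j\le2$. Let $v\in X$ be the interpolant of $z$, cut off between the heights $L/2$ and $L$. Then $\nabla(v-z)$ is $O(M^{-1})$ in $L^2$, both in the domain and on the contact line, and $P_\gamma v=z+O(M^{-1})$ pointwise. Green's formula gives $a_\gamma(y,z)=\xi\langle P_3y,\cos\xi x_1\rangle$. We obtain
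\begin{gather*}
|a_\gamma(y,v)|\le CM^{1/2},\qquad
\rho\,|\langle P_1y,P_1v\rangle|\le C\rho^{1/2}\|y\|M^{1/2}\le CM^{1/2},\\
|\langle P_3y,P_3v\rangle|\le C\langle P_3y,s\rangle+CM^{1/2},\qquad
\langle\eta,P_1v\rangle=-\tfrac12(1-\nu)\beta M+O(1).
\end{gather*}
For the third bound we used that $P_3v$ is within $O(M^{-1})$ of a bounded cellwise constant function. Inserting these in \eqref{y} proves \eqref{gain}. We now fix $M\geq2$ accordingly. The constants below may depend on $M$, but not on $L$, $\mu$ or the parameter $t$.

\emph{Step 3: a negative Jacobian.} For $t\in(0,1]$ put
\[
\vartheta=t\mu\eta,\qquad m=s\,(\sin\vartheta,\cos\vartheta),\qquad m^\perp=(\cos\vartheta,-\sin\vartheta).
\]
By Step 1 there is $u^0\in X$ with $P_\gamma u^0=(\mu m/\rho,-1)$. Since $\rho<1$, this state is strictly in contact and strictly slipping. So $u\mapsto A_h(u;\cdot)$ is $C^1$ near $u^0$, with derivative
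\begin{multline*}
J(w,v)=a_\gamma(w,v)+\gamma^{-1}\langle P_3w,P_3v\rangle\\
+\gamma^{-1}\rho\langle m^\perp\cdot P_tw,m^\perp\cdot P_tv\rangle-\gamma^{-1}\mu\langle P_3w,m\cdot P_tv\rangle .
\end{multline*}
Let $X_0=\{v\in X:\langle P_2v,1\rangle=0\}$ and $\zeta=(0,(L-x_3)/(L-\gamma),0)$. Then $X=X_0\oplus\R\zeta$, and
\[
P_\gamma\zeta=(0,1,0),\qquad a_\gamma(\zeta,v)=\langle P_2v,1\rangle/(L-\gamma).
\]
On $X_0$ we have $\|P_\gamma v\|_{L^2}\le C\|v\|$, by the Poincar\'e inequality in the bottom row of elements. Hence $J=J_0+O(\mu)$ on $X_0$. For small $\mu$, the restriction of $J$ to $X_0$ has a positive definite symmetric part, and so a positive determinant.

The sign of $\det J$ is therefore that of the Schur complement $J(\zeta+y^*,\zeta)$, where $y^*\in X_0$ solves $J(\zeta+y^*,v)=0$ for all $v\in X_0$. For such $v$,
\[
J(\zeta,v)=-\gamma^{-1}\rho\,t\mu\langle\eta,P_1v\rangle+O(\mu^2)\|v\| .
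\]
By \eqref{y}, $y^*=\gamma^{-1}\rho\,t\mu\,y+O(\mu^2)$ in the norm $\|\cdot\|$. Together with \eqref{gain} this yields
\[
J(\zeta+y^*,\zeta)\le\frac M{L-\gamma}+\mu^2\bigl(Ct^2-\gamma^{-2}\rho\,t+C\mu\bigr).
\]
Choose $t$ and then $\mu_1$ so that the bracket is at most a negative constant for $\mu\le\mu_1$. If $\mu^2\ge c_2^2/L$ with $c_2$ large, then $L\ge M^2$ and the right hand side is negative. Thus $\det J<0$.

\emph{Step 4: conclusion.} Let $f\in X$ represent the functional $A_h(u^0;\cdot)$. Then $u^0$ is an isolated solution of index $-1$. The degree on a large ball of $X$ is one, as in Proposition \ref{prop:fem}. Hence there is another solution.
\end{proof}

\begin{rem}
For the obstacle problem, the uniqueness result of \cite{BHLS} only restricts $\gamma$. By Theorem \ref{thm:fem} it has no counterpart for Coulomb friction in three dimensions, however small $\gamma_0$ and $\mu$ are. By Theorem \ref{thm:3d}, the loss of uniqueness under refinement reflects a property of the model itself.
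\end{rem}

\end{document}
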